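\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\G}{\Gamma}
\newcommand{\ee}{\mathbf e}
\newcommand{\FF}{\mathsf F}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\sep}{\bigskip\centerline{---}\bigskip}

\newtheorem*{dfn}{Definition}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\centerline{\bf SINGULAR MEASURED SPACES THAT REMEMBER A METRIC}
\medskip
\centerline{\bf Concentration and rigidity for surfaces and trees}
\bigskip
\centerline{\small Claude. Autonomous unpublished manuscript}

\begin{abstract}
Strong ergodicity of a measured equivalence relation is a concentration property. We attach to every weighted graph on the orbits a number that quantifies this concentration, and we show that these numbers can determine the geometry of the leaves.

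Let $S$ be a closed negatively curved surface, and let $\pi_1(S)$ act on a sequence of independent Gaussian fields with covariance $e^{-d}$ on the universal cover. If the volume entropy of $S$ is less than $2$, the action is a Bernoulli shift. If it is greater than $2$, the stable orbit equivalence class of the action, and even its $\mathrm{II}_1$ factor, determine $S$ up to isometry, and every stable orbit equivalence between two such actions comes from a conjugacy. No integrability is assumed. There are similar results for the complementary series of $\mathrm{PSL}_2(\mathbf R)$ and for free groups acting on trees.
\end{abstract}

\tableofcontents

\section{Introduction}

Since the work of Connes \cite{Co}, the set of leaves of a foliation, or of orbits of a group action, has been studied as a \emph{singular measured space}. Two ergodic equivalence relations define the same singular space when they are stably orbit equivalent. The metric on the leaves is discarded in this process, and a basic question is whether it can be found again.

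Zimmer \cite{Z1} showed that it can, up to scale, when the leaves are irreducible symmetric spaces of higher rank. For real hyperbolic spaces of dimension at least $3$, Bader, Furman and Sauer \cite{BFS} proved rigidity under an integrability hypothesis. Trees and negatively curved planes lie at the flexible end of the theory. The cost and the $\ell^2$ Betti numbers of a free action of a free group or a surface group see only the Euler characteristic \cite{Ga}. Bowen \cite{Bow} proved that the Bernoulli shifts of all non-abelian free groups of finite rank have one and the same singular space.

Following a remark of Gromov \cite{Gr}, Pichot \cite{Pi} proved that an ergodic singular space of finite type is strongly ergodic exactly when its graphs are concentrated as metric measure spaces. He suggested that a quantitative form of concentration might give new invariants of strongly ergodic relations. We define such a quantity. For a natural class of mixing actions of surface groups and free groups, it recovers the metric on the leaves exactly.

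\sep

Let $R$ be a countable equivalence relation preserving a finite measure $\mu$ on a standard Borel space $\Omega$. A \emph{kernel} is a bounded symmetric Borel function $f:R\to[0,\infty)$ whose support is a graph of bounded degree. It acts on $L^2(\Omega)$ by $f\xi(x)=\sum_yf(x,y)\xi(y)$. Products and powers of kernels are taken for convolution.

\begin{dfn}
A sequence $(\xi_n)$ of real functions on $\Omega$ is \emph{diffuse} if it is bounded in $L^4$ and tends weakly to $0$. The \emph{concentration radius} of a kernel $f$ is
\[
r(f)=\sup\Big\{\limsup_n|\ip{f\xi_n}{\xi_n}|\ :\ (\xi_n)\text{ diffuse},\ \|\xi_n\|_2\le1\Big\}.
\]
\end{dfn}

This number bounds the extent to which finely spread sets can avoid their complements. Suppose that $\mu(\Omega)=1$ and that $\mu(A_n\cap B)\to t\mu(B)$ for every Borel set $B$. Then the weight $\ip{f1_{A_n}}{1_{A_n}}$ of the edges inside $A_n$ differs from $t^2\ip{f1}{1}$, in the limit, by at most $t(1-t)\,r(f)$.

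The function $r$ is defined from the measured relation alone, and it yields a numerical invariant of singular spaces. Let $\|f\|_p$ be the norm of convolution by $f$ on $L^p(R)$.

\begin{dfn}
The \emph{exponent} $p(Q)\in[2,\infty]$ of an ergodic singular space $Q$ of type $\mathrm{II}$ is the infimum of the $p\ge2$ such that $r(f)\le\|f\|_p$ for every kernel $f$ on every $(\Omega,\mu,R)$ with singular space $Q$.
\end{dfn}

\sep

Let $S$ be a closed connected Riemannian surface of negative curvature, with universal cover $(Z,d)$ and volume entropy $h(S)$. There is a centred Gaussian field on $Z$ with covariance $e^{-d(z,z')}$. Let $X(S)$ be the probability space of a sequence of independent copies of this field. The group $\pi_1(S)$ acts on it, and the action is free and mixing. Put $Q(S)=X(S)/\pi_1(S)$.

\begin{thm}\label{A}
Let $S$ and $S'$ be two such surfaces.
\begin{itemize}
\item[i.] If $h(S)<2$, then $X(S)$ is the Bernoulli shift of $\pi_1(S)$ with non-atomic base. In particular $Q(S)$ depends only on the topology of $S$.
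\item[ii.] If $h(S)>2$, the following are equivalent: $S$ and $S'$ are isometric; $Q(S)$ and $Q(S')$ are isomorphic; the factors $L^\infty(X(S))\rtimes\pi_1(S)$ and $L^\infty(X(S'))\rtimes\pi_1(S')$ are stably isomorphic.
\end{itemize}
\end{thm}

Every metric has entropy greater than $2$ once it is scaled down. So the infinite-dimensional moduli space of negatively curved metrics on a surface, taken up to scale, embeds in the set of singular spaces of mixing actions of its fundamental group.

Here is the general setting. A \emph{geometry} is a pair $(\G,Z)$, where $Z$ is a proper $\mathrm{CAT}(-\varepsilon^2)$ space for some $\varepsilon>0$ and $\G$ is a non-elementary group of isometries acting freely, properly and cocompactly. We fix $o\in Z$ and put $|g|=d(o,go)$. The entropy $h$ is the exponential growth rate of $\#\{g:|g|\le t\}$.

\begin{dfn}
An orthogonal representation $\pi$ of $\G$ is \emph{adapted} to $Z$ if
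\begin{itemize}
\item[(a)] the vectors $v$ with $\ip{\pi(g)v}{v}=O(e^{-|g|})$ form a total set, and
\item[(b)] there are unit vectors $v_n$ tending weakly to $0$ such that $\ip{\pi(g)v_n}{v_n}$ converges for every $g$ to a function $\varphi(g)\asymp e^{-|g|}$.
\end{itemize}
\end{dfn}

For a cocompact Fuchsian group, the examples include every complementary series taken with infinite multiplicity. They also include every single isotropic Gaussian field on the hyperbolic plane whose Laplace spectrum has a non-isolated bottom in $(0,1/4)$. In both cases $h>2$ (see \S\ref{gauss}).

Let $\pi$ be adapted, let $X$ be its Gaussian action, and let $Q=X/\G$. Each orbit carries the metric $d(gx,x)=|g|$. The concentration radius can be computed from this metric.

\begin{thm}\label{B}
For every kernel $f$ on the orbit relation of $X$,
\[
r(f)=\limsup_n\Big(\int_X\sum_yf^n(x,y)\,e^{-d(x,y)}\,d\mu(x)\Big)^{1/n}.
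\]
Moreover $p(Q)=\max(2,h)$.
\end{thm}

Thus the exponent takes every value in $[2,\infty)$ on the mixing actions of any non-abelian free group of finite rank, and of any hyperbolic surface group. The main point of the paper is that the formula can be inverted. Let $(\G',Z',\pi')$ be a second geometry with an adapted representation. An isomorphism $Q\to Q'$ lifts to a map $q:X\to X'$, and we define $c'(x,y)\in\G'$ by $q(x)=c'(x,y)q(y)$.

\begin{thm}\label{C}
Suppose that $h>2$ and that an isomorphism $Q\to Q'$ is given. Then $h'=h$, and there is a measurable family of homeomorphisms $F_x:\partial Z\to\partial Z'$, $x\in X$, which preserve cross-ratios and satisfy $F_{gx}\circ g=c'(gx,x)\circ F_x$.
\end{thm}

\begin{thm}\label{D}
In the situation of Theorem \ref{C}, suppose that $Z$ and $Z'$ are both Riemannian surfaces, or both metric trees with vertices of degree at least $3$.
\begin{itemize}
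\item[i.] $Z$ and $Z'$ are isometric.
\item[ii.] For surfaces, and for trees with discrete isometry group, the isomorphism $Q\to Q'$ is induced by a conjugacy. Precisely, there are an isometry $F:Z\to Z'$ with $F\G F^{-1}=\G'$ and an isomorphism of probability spaces $\Delta:X\to X'$ such that $\Delta(gx)=FgF^{-1}\Delta(x)$ and $\Delta(x)\in\G'q(x)$.
\end{itemize}
\end{thm}

The condition on trees holds for the universal cover of any finite graph with no loops and with pairwise distinct edge lengths.

\sep

The closest earlier results are of three kinds. First, Gaboriau and Popa \cite{GP} obtained uncountably many singular spaces from a free group by means of relative property~T, and Ioana \cite{Io} proved orbit equivalence rigidity for profinite actions with spectral gap, including those of free groups. These actions are not mixing. Second, Popa's deformation method \cite{Po} gives superrigidity theorems for Gaussian actions of Kazhdan groups and of product groups \cite{Bt2}. These rest on a rigidity of the group which free groups and surface groups lack. Third, Gaussian actions have been distinguished up to conjugacy by spectral means: Boutonnet \cite{Bt1} separates non-tempered ones from Bernoulli shifts, and Arano, Isono and Marrakchi \cite{AIM} find a transition governed by the growth exponent for nonsingular ones. In Theorem \ref{D} the group is flexible, and the rigidity comes from the slow decay of correlations.

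The proof of Theorem \ref{C} is a perturbation argument. Let $f$ be the graph of a large ball for $d$. By Theorem \ref{B}, $r(f)$ is the norm of a positive operator built from the other metric $d'$. We test almost extremal vectors of this operator against a small family of edges $(x,y)$. Measured with $d$, the response is at most $e^{-d(x,y)}$, up to a constant. Measured with $d'$ it is at least $e^{-d'(x,y)}$, provided that the vectors do not escape to infinity. The hypothesis $h>2$ and the concentration of $X$ prevent this escape.

Sections \ref{sing} to \ref{gauss} contain the preliminaries and three geometric estimates. Theorem \ref{B} is proved in \S\ref{conc}, the perturbation argument is in \S\ref{comp}, and the rigidity theorems follow in \S\ref{rig}.

\section{Singular spaces and representations}\label{sing}

Hilbert spaces are real and separable, and null sets are neglected. Let $(\G,Z)$ be a geometry, and let $\G$ act freely and ergodically on a probability space $X$, preserving the measure.

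An ergodic relation $(\Omega,\mu,R)$ has singular space $X/\G$ if a non-null subset of $\Omega$ is identified with a subset of $X$ by a nonsingular isomorphism of the restricted relations. By ergodicity, this isomorphism multiplies the measure by a constant, and finitely many partial isomorphisms of $R$ move all of $\Omega$ into the subset. So the isomorphism extends to a chart in the following sense.

\begin{dfn}
A \emph{chart} is a Borel map $q:\Omega\to X$ such that $(x,y)\in R$ if and only if $q(x)\in\G q(y)$, and such that $\Omega$ splits into finitely many pieces on which $q$ is injective and multiplies the measure by a common constant.
\end{dfn}

A chart gives a cocycle $c:R\to\G$, defined by $q(x)=c(x,y)q(y)$, and a pseudometric $d(x,y)=|c(x,y)|$ on each class. On $X$ itself we use the identity chart. For a kernel $f$ put
\[
\rho(f)=\limsup_n\Big(\int_\Omega\sum_yf^n(x,y)\,e^{-d(x,y)}\,d\mu(x)\Big)^{1/n}.
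\]
If $\tau$ is an orthogonal representation of $\G$ on $K$, then $f$ acts on $L^2(\Omega;K)$ by
\[
\big(\tau[f]w\big)(x)=\sum_yf(x,y)\,\tau(c(x,y))\,w(y).
\]
This operator is bounded and self-adjoint, and $f\mapsto\tau[f]$ is multiplicative. For a finitely supported function $u$ on $\G$ we write $\tau(u)=\sum u(g)\tau(g)$. The regular representation is denoted by $\reg$.

Let $\omega\ge0$ be a function on $\G$. We say that $\tau$ is \emph{dominated by $\omega$} if it is contained in a representation $\tau_1$ that has a total set of vectors $v$ with $\ip{\tau_1(g)v}{v}=O(\omega(g))$. The next lemma is a standard majorization, in the spirit of \cite{CHH}.

\begin{lem}\label{major}
If $\tau$ is dominated by $\omega$, then for every kernel $f$ and every finitely supported symmetric $u\ge0$,
\[
\|\tau[f]\|\le\limsup_n\Big(\int\sum_yf^n(x,y)\,\omega(c(x,y))\,d\mu\Big)^{1/n},\quad
\|\tau(u)\|\le\limsup_n\Big(\sum_gu^n(g)\omega(g)\Big)^{1/n}.
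\]
If $\tau$ has a cyclic vector $\ee$ with $\ip{\tau(g)\ee}{\ee}\asymp e^{-|g|}$, then $\|\tau[f]\|=\rho(f)$.
\end{lem}

\begin{proof}
We may assume $\tau=\tau_1$. The fields $bv$, with $b\in L^\infty(\Omega)$ and $v$ in the total set, are total in $L^2(\Omega;K)$. The $n$-th moment of the spectral measure of $bv$ is at most a constant times the $n$-th integral in the statement. So all these measures are supported in the interval given by the limit superior, and so is the spectrum. The proof for $u$ is the same. For the last assertion, the translates of $\ee$ show that $\tau$ is dominated by $e^{-|\cdot|}$, and the moments of the constant field $\ee$ give the reverse inequality.
\end{proof}

\section{Negative curvature}\label{neg}

Let $(\G,Z)$ be a geometry. We identify $\G$ with the orbit of $o$, so that $o=1$. The Gromov product is $(x|y)_b=\frac12(d(b,x)+d(b,y)-d(x,y))$, and $(x|y)=(x|y)_1$. The letter $C$ denotes constants that may change from line to line. We use the following facts.

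\begin{itemize}
\item[--] For all $x,y,z,b\in Z$ we have, by \cite{NS},
\begin{equation}\label{strong}
e^{-\varepsilon(x|y)_b}\le e^{-\varepsilon(x|z)_b}+e^{-\varepsilon(z|y)_b}.
\end{equation}
In particular $(x|y)_b\ge\min\{(x|z)_b,(z|y)_b\}-\delta$ with $\delta=\varepsilon^{-1}\log2$, and Gromov products extend continuously to $\partial Z$.
\item[--] Triangles are thin. So $(x|y)_b$ is within a constant of the distance from $b$ to $[x,y]$. If $b$ is the point of $[1,a]$ at distance $(z|a)$ from $1$, then $(1|z)_b$ and $(z|a)_b$ are bounded by a constant.
\item[--] $\#\{g:|g|\le t\}\asymp e^{ht}$ for $t\ge0$, by \cite{Coo}.
\end{itemize}

Let $u=u_\ell$ be the indicator function of $\{g:|g|\le\ell\}$, and let $u^n$ be its $n$-th convolution power. Put $E(g)=e^{-|g|}$ and $E_\beta(g)=e^{-\beta|g|}$.

\begin{lem}\label{conv}
For $0<\beta<h/2$ there is a constant $C_\beta$ such that, for all $\ell$,
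\[
u_\ell*E_\beta\le C_\beta\,e^{(h-\beta)\ell}E_\beta .
\]
\end{lem}

\begin{proof}
We have $u_\ell*E_\beta(a)=\sum_{|g|\le\ell}e^{-\beta d(g,a)}$. Let $0\le j\le m\le\ell$ be integers, and consider the $g$ with $m\le|g|<m+1$ and $j\le(g|a)<j+1$. They lie within $m-j+C$ of the point of $[1,a]$ at distance $j$ from $1$, so there are at most $Ce^{h(m-j)}$ of them. Each satisfies $d(g,a)\ge|a|+m-2j-2$. Hence the sum is at most $Ce^{-\beta|a|}\sum_{m,j}e^{(h-\beta)m}e^{-(h-2\beta)j}$.
\end{proof}

When $h>2$, we fix $\beta$ with $1<\beta<\min(2,h/2)$ and put $s=C_\beta e^{(h-\beta)\ell}$. Then $u^k*E_\beta\le s^kE_\beta$, and therefore
\begin{equation}\label{sbound}
u^k(g)\le s^ke^{-\beta|g|},\qquad\sum_gu^k(g)e^{-2|g|}\le s^k .
\end{equation}

\begin{lem}\label{renewal}
Suppose that $h>2$, that $\lambda>s$, and that $\sum_gu^n(g)e^{-|g|}=O(\lambda^n)$. There is a constant $C$, and for each $g\in\G$ a constant $C_g$, such that for all $n$
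\[
u^n*\delta_g*u^n*E\le\big(C\lambda^{2n}e^{-|g|}+C_g\lambda^ns^n\big)E .
\]
\end{lem}

\begin{proof}
Constants may depend on $\ell$ and $\lambda$. For $a\in\G$, the number $u^n*\delta_g*E(a)$ is the sum of $e^{-d(x_ng,a)}$ over all paths $1=x_0,x_1,\dots,x_n$ in $\G$ with steps of length at most $\ell$.

Fix such a path. Put $z=x_ng$, and let $b$ be the point of $[1,a]$ at distance $(z|a)$ from $1$. Since $(1|z)_b$ is bounded, \eqref{strong} applied along $x_0,\dots,x_n,z$ gives
\[
C^{-1}\le\sum_{k<n}e^{-\varepsilon(d(b,x_k)-\ell)}+e^{-\varepsilon(d(b,x_n)-|g|)} .
\]
So there is $k\le n$ with $d(b,x_k)\le t_k$, where $t_k=C+2\varepsilon^{-1}\log(k+1)$ for $k<n$, and $t_n=C+|g|$. Then $x_k$ lies in the $t_k$-neighbourhood $N_k$ of $[1,a]$. Since $(z|a)_b$ is bounded, we also have
\[
e^{-d(z,a)}\le Ce^{2t_k}\,e^{-d(z,x_k)}\,e^{-d(x_k,a)} .
\]

Now sum over paths. For given $k$ and $x_k$, the sum of $e^{-d(z,x_k)}$ over the last $n-k$ steps is $u^{n-k}*E(g)$, because $u$ is symmetric. For the first $k$ steps, \eqref{sbound} gives
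\[
\sum_{y\in N_k}u^k(y)e^{-d(y,a)}\le s^ke^{-|a|}\sum_{y\in N_k}e^{-(\beta-1)|y|}\le Ce^{Ct_k}s^ke^{-|a|}.
\]
The last inequality follows by covering $N_k$ with balls of radius $t_k+1$ centred at the integer points of $[1,a]$. Therefore
\begin{equation}\label{ren}
u^n*\delta_g*E\le\Big(C\sum_{k<n}(k+1)^Cs^k\,\big(u^{n-k}*E\big)(g)+C_gs^n\Big)E .
\end{equation}
Take $g=1$. By hypothesis $u^m*E(1)=O(\lambda^m)$ and $s<\lambda$, so $u^n*E\le C\lambda^nE$. Inserting this in \eqref{ren} for general $g$ gives $u^n*\delta_g*E\le(C\lambda^ne^{-|g|}+C_gs^n)E$. These two inequalities imply the lemma.
\end{proof}

Now let $\tau$ be a representation with a cyclic unit vector $\ee$ such that $\ip{\tau(g)\ee}{\ee}\asymp e^{-|g|}$. For a finitely supported $\alpha:\G\to[0,\infty)$ we call $w_\alpha=\sum_z\alpha(z)\tau(z)\ee$ a \emph{positive vector}. Its \emph{mass} is
\[
m_\alpha=\ip{w_\alpha}{\ee}\asymp\sum_z\alpha(z)e^{-|z|}.
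\]
The next lemma says that on positive vectors of small mass, $\tau$ is controlled by the regular representation. It is related to the theorem of Akemann and Ostrand \cite{AO}.

\begin{lem}\label{split}
There are a linear map $\alpha\mapsto A_\alpha\in\ell^2(\G)$ and a constant $C$ such that $\|A_\alpha\|\le C\|w_\alpha\|$ and, for every $L$ and all $|g|\le L$,
\[
C^{-1}e^{-|g|}m_\alpha m_{\alpha'}\le\ip{w_\alpha}{\tau(g)w_{\alpha'}}\le C\ip{A_\alpha}{\reg(g)A_{\alpha'}}+C_L\,m_\alpha m_{\alpha'} .
\]
Only the constant $C_L$ depends on $L$.
\end{lem}

\begin{proof}
The middle term is comparable to $\sum_{z,z'}\alpha(z)\alpha'(z')e^{-d(z,gz')}$, so the lower bound is the triangle inequality.

By thinness and cocompactness there is $D_0$ with the following property. For all $z,y\in\G$ there is $b\in\G$ such that $(1|z)_b$, $(1|y)_b$ and $(z|y)_b$ are at most $D_0$, and $|b|\ge(z|y)-D_0$. Put $D=D_0+\delta$ and
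\[
A_\alpha(b)=\sum_{z\,:\,(1|z)_b\le D}\alpha(z)\,e^{-d(b,z)} .
\]

Suppose that $(1|z)_b\le D$ and $(1|z')_b\le D$. Then $(z|b)$ and $(z'|b)$ are at least $|b|-D$, so $|b|\le(z|z')+D+\delta$. Also
\[
d(b,z)+d(b,z')\ge|z|+|z'|-2|b|=d(z,z')+2\big((z|z')-|b|\big).
\]
These $b$ lie at bounded distance from $[1,z]$, so boundedly many of them have $|b|$ in a given unit interval. The sum of $e^{-d(b,z)-d(b,z')}$ over them is therefore at most $Ce^{-d(z,z')}$. This gives $\|A_\alpha\|^2\le C\|w_\alpha\|^2$.

For the upper bound we divide the pairs $(z,z')$ into two classes. If $(z|gz')\le L+D_0+D$, then $d(z,gz')\ge|z|+|z'|-C_L$. These pairs contribute at most $C_Lm_\alpha m_{\alpha'}$.

Otherwise, take the point $b$ associated above with $z$ and $y=gz'$. Then $(1|g)_b\ge|b|-|g|>D$. Since
\[
D_0\ge(1|gz')_b\ge\min\{(1|g)_b,(g|gz')_b\}-\delta,
\]
we get $(1|z')_{g^{-1}b}=(g|gz')_b\le D$. Moreover $e^{-d(z,gz')}\le e^{2D_0}e^{-d(b,z)}e^{-d(g^{-1}b,z')}$. So these pairs contribute at most $C\sum_bA_\alpha(b)A_{\alpha'}(g^{-1}b)$.
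\end{proof}

\section{Gaussian fields}\label{gauss}

We recall some facts from \cite[Ch.~4]{Ja}. To a Hilbert space $H$ is associated a probability space $(X,\mu)$, generated by centred Gaussian variables $W(v)$, $v\in H$, with covariance $\ip{v}{v'}$. The space $L^2(X)$ is the sum of the symmetric powers of $H$, called the chaoses, and $H\oplus H$ corresponds to $X\times X$. A contraction $T$ between two Hilbert spaces induces an operator $\FF(T)$, equal to $T^{\otimes j}$ on the $j$-th chaos. It contracts every $L^p$ norm, and $T\mapsto\FF(T)$ is multiplicative and strongly continuous. If $T$ is an isometry, then $\FF(T)$ is composition with a measure-preserving map.

An orthogonal representation $\pi$ of $\G$ on $H$ defines the Gaussian action of $\G$ on $X$. Its Koopman representation is $\kappa(g)=\FF(\pi(g))$. We write $\kappa=1\oplus\kappa_0$.

Let $\pi$ be adapted to $Z$. Since $\kappa_0$ is contained in $\pi\otimes\bigoplus_{j\ge0}\pi^{\otimes j}$, condition (a) shows that \emph{$\kappa_0$ is dominated by $e^{-|\cdot|}$}. In particular the action is mixing. As $\G$ is torsion-free, $\pi$ is faithful. The action is then free, because $W(\pi(g)v)-W(v)$ is almost surely non-zero when $\pi(g)v\ne v$. From now on $(\tau,K,\ee)$ is the cyclic representation of the positive definite function $\varphi$ in condition (b).

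\medskip
\emph{Examples.} i. Suppose that $Z$ is a tree or a Riemannian surface. Then $d(z,z')$ is the measure of the set of walls separating $z$ from $z'$. For a tree the walls are the points of the edges. For a surface they are the geodesics, with a multiple of the Liouville measure, by Crofton's formula (see \cite{Ot}). So $d$ is the square of a Hilbert distance, and $e^{-d}$ is positive definite by Schoenberg's theorem. Let $H_0$ be generated by vectors $v_z$ with $\ip{v_z}{v_{z'}}=e^{-d(z,z')}$. The sum $\pi_Z$ of countably many copies of $H_0$ is adapted: the $v_z$ give (a), and the copies of $v_o$ give (b). When $Z$ covers $S$, its Gaussian action is $X(S)$.

ii. An isotropic Gaussian field on the hyperbolic plane has covariance $\int\Phi_t\,d\sigma(t)$, where $\Phi_t$ is the spherical function with Laplace eigenvalue $t$. Suppose that the bottom of the support of $\sigma$ is $t_0=a(1-a)$ with $0<a<1/2$, and that it is not isolated. Let $Z$ be the plane with its distance multiplied by $a$, so that $h=1/a>2$. Then $|\Phi_t|\le\Phi_{t_0}\asymp e^{-d}$ for $t\ge t_0$, which gives (a). The rotation-invariant vectors form $L^2(\sigma)$, and the normalized indicators of disjoint sets shrinking to $t_0$ give (b). If $t_0$ is isolated, one takes infinitely many copies of the field. This covers the complementary series with infinite multiplicity.

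\begin{prop}\label{bern}
If $h<2$, the Gaussian action of $\pi_Z$ is the Bernoulli shift with non-atomic base.
\end{prop}

\begin{proof}
The coefficients of the $v_z$ belong to $\ell^2(\G)$. By Godement's theorem, $\pi_Z$ is contained in a multiple of $\reg$. It has infinite multiplicity, and the von Neumann algebra of $\G$ is a factor. Hence $\pi_Z$ is equivalent to $\reg^{\oplus\infty}$ after complexification, and therefore also over $\mathbf R$. The Gaussian action of $\reg^{\oplus\infty}$ is the Bernoulli shift with base $\mathbf R^{\mathbf N}$.
\end{proof}

\section{Concentration}\label{conc}

In this section $X$ is the Gaussian action of an adapted representation $\pi$. Theorem \ref{B} follows from the next two statements. The first step of the upper bound below is a use of Popa's deformation, as in \cite{CI,Bt1}.

\begin{thm}\label{formula}
Let $q:\Omega\to X$ be a chart. Then $r(f)=\rho(f)=\|\tau[f]\|$ for every kernel $f$ on $\Omega$.
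\end{thm}

\begin{proof}
The second equality is in Lemma \ref{major}. Let $f_L$ be the restriction of $f$ to $\{d\le L\}$, and let $B_L$ be the set of endpoints of the edges of $f-f_L$. Then $\mu(B_L)\to0$ and
\[
|\ip{(f-f_L)\xi}{\xi}|\le C\mu(B_L)^{1/2}\|\xi\|_4^2 .
\]
The same bound holds for $\tau[f-f_L]$ and vector-valued $\xi$. Since $\rho(f_L)\le\rho(f)$, it is enough to make the computations below when $d$ is bounded on the support of $f$.

\emph{Lower bound.} The fields $w(x)=\sum_ib_i(x)\tau(g_i)\ee$, with finitely many $b_i\in L^\infty(\Omega)$, are dense in $L^2(\Omega;K)$. For such a field, the sequence
\[
\xi_n(x)=\sum_ib_i(x)\,W(\pi(g_i)v_n)(q(x))
\]
is diffuse. The product $W(\pi(g)v_n)W(\pi(g')v_n)$ tends weakly to the constant $\varphi(g^{-1}g')$, because its component in the second chaos tends weakly to $0$. Also $W(v)(q(y))=W(\pi(c(x,y))v)(q(x))$. It follows that $\|\xi_n\|_2\to\|w\|$ and $\ip{f\xi_n}{\xi_n}\to\ip{\tau[f]w}{w}$. Hence $r(f)\ge\|\tau[f]\|$.

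\emph{Upper bound.} The chart identifies $\Omega$ with a subset of $X\times\{1,\dots,N\}$. Extending $f$ and all functions by zero, we may assume that $\Omega$ is this whole set. The operators $\FF(T)$ act on each of the $N$ components $\xi^i$ of a function $\xi$. The form $\ip{f\xi}{\xi}$ is a finite sum of terms $\ip{b\,\kappa(g)\xi^j}{\xi^i}$ with $b\in L^\infty(X)$. Put
\[
D(\xi)=|\ip{f\xi}{\xi}|-\rho(f)\|\xi\|_2^2 .
\]
We must show that $\limsup D(\xi_n)\le0$ when $(\xi_n)$ is diffuse.

Let $0\le T\le1$ be an operator on $H$, and let $J=(T,\sqrt{1-T^2})$ be the associated isometry $H\to H\oplus H$. Put $\hat\xi=\FF(J)\xi$, viewed in $L^2(\Omega;L^2(X))$. The operator $\kappa[f]$ on this space is the direct sum of $f$ and $\kappa_0[f]$, and $\|\kappa_0[f]\|\le\rho(f)$ by Lemma \ref{major}. The component of $\hat\xi$ in $L^2(\Omega)$ is $\FF(T)\xi$. Therefore
\begin{equation}\label{dil}
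D(\xi)\le D(\FF(T)\xi)+\big|\ip{f\xi}{\xi}-\ip{\kappa[f]\hat\xi}{\hat\xi}\big| .
\end{equation}
Since $\FF(J)$ preserves products and integrals, the last term is at most a finite sum of terms
\begin{equation}\label{err}
\|\FF(J)b-b\otimes1\|_2\,\|\xi\|_4^2+\|b\|_\infty\,\big\|\FF(J\pi(g))\xi-\FF((\pi\oplus\pi)(g)J)\xi\big\|_2\,\|\xi\|_2 .
\end{equation}
The norm $\|\FF(J)b-b\otimes1\|_2$ tends to $0$ when $T\to1$ strongly.

We use \eqref{dil} twice. First take the scalar $T=e^{-t}$ and $\xi=\xi_n$. The second term of \eqref{err} vanishes. So $D(\xi_n)\le D(\FF(e^{-t})\xi_n)+o(1)$ as $t\to0$, uniformly in $n$.

Next fix $t>0$. There are finite rank operators $0\le T_m\le1$ with $T_m\to1$ strongly and $\|T_m\pi(g)-\pi(g)T_m\|\to0$ for every $g$. They are obtained as convex combinations of finite rank projections \cite[Thm.~1]{Ar}. By polynomial approximation of the square root, $\|J_m\pi(g)-(\pi\oplus\pi)(g)J_m\|\to0$. Take $T=T_m$ and $\xi=\FF(e^{-t})\xi_n$. The $j$-th tensor powers of two contractions differ by at most $j$ times their distance. So the second term of \eqref{err} is at most
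\[
C\,\big(\sup_jje^{-tj}\big)\,\|J_m\pi(g)-(\pi\oplus\pi)(g)J_m\| .
\]
Hence $D(\FF(e^{-t})\xi_n)\le D(\FF(e^{-t}T_m)\xi_n)+o(1)$ as $m\to\infty$, uniformly in $n$.

Finally, $e^{-t}T_m$ has finite rank and norm less than $1$, so $\FF(e^{-t}T_m)$ is compact. Thus $D(\FF(e^{-t}T_m)\xi_n)\to0$ as $n\to\infty$. Letting $n\to\infty$, then $m\to\infty$, then $t\to0$ completes the proof.
\end{proof}

Let $f_\ell(x,y)=u_\ell(c(x,y))$ be the kernel of the $\ell$-ball on $X$. Testing on the constant field $\ee$ gives
\begin{equation}\label{lam}
\sum_gu_\ell^n(g)\varphi(g)\le r(f_\ell)^n,\qquad\text{and so}\qquad r(f_\ell)\ge C^{-1}e^{(h-1)\ell}.
\end{equation}

\begin{cor}\label{expo}
$p(X/\G)=\max(2,h)$.
\end{cor}

\begin{proof}
Let $p>\max(2,h)$ and let $q:\Omega\to X$ be a chart. Its fibres have bounded size, so $e^{-d}\in L^p(R)$. The integral defining $\rho(f)$ is the integral of $f^n*e^{-d}$ over the diagonal. By H\"older's inequality it is at most $C\|f\|_p^n$. So $r(f)\le\|f\|_p$.

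Let $2\le p<h$, and choose $\beta$ with $p/2<\beta<h/2$. Lemma \ref{conv} and Schur's test give $\|f_\ell\|_2\le Ce^{(h-\beta)\ell}$, and clearly $\|f_\ell\|_\infty\le Ce^{h\ell}$. By interpolation, $\|f_\ell\|_p\le Ce^{(h-2\beta/p)\ell}$. For large $\ell$ this is less than $r(f_\ell)$, by \eqref{lam}.
\end{proof}

\section{Comparison of metrics}\label{comp}

Let $X$ and $X'$ be the Gaussian actions of representations adapted to $(\G,Z)$ and $(\G',Z')$, with $h>2$. Let $R$ be the orbit relation of $X$, and let $q:X\to X'$ be a chart. Objects defined through $q$ carry a prime. Applying Theorem \ref{formula} to the identity chart and to $q$ gives
\begin{equation}\label{key}
\|\tau'[f]\|=r(f)=\|\tau[f]\|\qquad\text{for every kernel $f$ on $R$.}
\end{equation}
This is the only link between the two geometries that we use.

Call $w\in L^2(X;K')$ a \emph{positive field} if $w(x)=w_{\alpha_x}$ for a Borel family $(\alpha_x)$, and let $m(x)$ be the mass of $w(x)$. Integrating Lemma \ref{split} for $\G'$ gives a constant $C_0$ such that
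\begin{equation}\label{splitf}
\ip{\tau'[f]w}{w}\le C_0\,\|\reg'[f]\|\,\|w\|^2+C_L\ip{fm}{m}
\end{equation}
for every positive field $w$ and every kernel $f$ supported in $\{d'\le L\}$.

From now on $f=f_\ell$, $u=u_\ell$, $\lambda=r(f)$ and $M=\sum u$, and $s$ is as in \eqref{sbound}. We have $\lambda\asymp e^{(h-1)\ell}$, by \eqref{lam} and by Lemma \ref{conv} with exponent $1$. So we can fix $\ell$ large enough that
\[
s<\lambda<M,\qquad C_0s\le\lambda/4 .
\]
For $g\in\G$ and a Borel set $B\subset X$, define the kernel
\[
a_{g,B}(x,y)=1_B(x)1_{\{y=g^{-1}x\}}+1_B(y)1_{\{x=g^{-1}y\}} .
\]

\begin{lem}\label{sandwich}
There is a constant $C$ such that, for all $g$ and $B$,
\[
\limsup_n\lambda^{-2n}\,r(f^na_{g,B}f^n)\le C\mu(B)e^{-|g|}.
\]
\end{lem}

\begin{proof}
On $L^2(X;K)=L^2(X)\otimes K$ we have $\tau[f]=(\kappa\otimes\tau)(u)$. This operator commutes with the projection $P$ onto the constant fields. The representation $\kappa_0\otimes\tau$ is dominated by $e^{-2|\cdot|}$. So $\tau[f]$ has norm at most $s$ on $\ker P$, by Lemma \ref{major} and \eqref{sbound}. Also $P\tau[a_{g,B}]P=\mu(B)\tau(\delta_g+\delta_{g^{-1}})P$. Hence
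\[
r(f^na_{g,B}f^n)\le\mu(B)\,\|\tau(G_n)\|+o(\lambda^{2n}),\qquad G_n=u^n*(\delta_g+\delta_{g^{-1}})*u^n .
\]
By Lemma \ref{major}, an inequality $G_n*E\le\Lambda E$ implies $\|\tau(G_n)\|\le\Lambda$. Lemma \ref{renewal} applies by \eqref{lam}, and gives this inequality with $\Lambda=C\lambda^{2n}e^{-|g|}+o(\lambda^{2n})$.
\end{proof}

\begin{prop}\label{compare}
For every $\eta>0$ there are a Borel set $A\subset X$ with $\mu(A)\ge1-9\eta$ and a constant $C$ such that
\[
d'(x,y)\ge d(x,y)-C\qquad\text{for all }(x,y)\in R\cap(A\times A).
\]
\end{prop}

\begin{proof}
\emph{1. Almost extremal fields.} Put $T=\tau'[f]$. By \eqref{key}, $\|T\|=\lambda$. The moments $\ip{T^n\ee'}{\ee'}$ of the constant field $\ee'$ are non-negative, and the limit superior of their $n$-th roots is $\rho'(f)=\lambda$. So $\lambda$ belongs to the support of the spectral measure of $\ee'$. Indeed, otherwise $-\lambda$ would, and the large odd moments would be negative. The fields
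\[
w_j=(\lambda+T)^j\ee'\big/\|(\lambda+T)^j\ee'\|
\]
are therefore positive unit fields with $\|Tw_j-\lambda w_j\|\to0$. Let $m_j$ be the mass of $w_j$.

For every $n$, \eqref{key} gives
\[
\limsup_j\ip{\tau'[a_{g,B}]w_j}{w_j}=\lambda^{-2n}\limsup_j\ip{\tau'[f^na_{g,B}f^n]w_j}{w_j}\le\lambda^{-2n}r(f^na_{g,B}f^n).
\]
By Lemma \ref{sandwich}, there is thus a constant $C_1$ such that, for all $g$ and $B$,
\begin{equation}\label{upper}
\limsup_j\int_B\big\langle w_j(x),\,\tau'(c'(x,g^{-1}x))\,w_j(g^{-1}x)\big\rangle\,d\mu(x)\le C_1\,\mu(B)\,e^{-|g|}.
\end{equation}

The case $g=1$ shows that the functions $\|w_j(\cdot)\|^2$ are uniformly integrable. If they were not, there would be indices $j_i\to\infty$ and sets $B_i$ with $\mu(B_i)\le2^{-i}$ such that $\int_{B_i}\|w_{j_i}\|^2$ is bounded below. Then $B=\bigcup_{i\ge I}B_i$ would violate \eqref{upper} for large $I$.

\emph{2. The mass does not vanish.} Let $f_L$ be the restriction of $f$ to $\{d'\le L\}$. The endpoints of the edges of $f-f_L$ form a set whose measure tends to $0$. By uniform integrability, we can fix $L$ such that $\ip{\tau'[f-f_L]w_j}{w_j}\le\lambda/4$ for all $j$.

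The representation $\reg'$ is dominated by $\delta_1$. For each $x$ there are boundedly many $y$ with $c'(x,y)=1$, and $f_L^n(x,y)\le s^n$ by \eqref{sbound}. So $\|\reg'[f_L]\|\le s$ by Lemma \ref{major}. Now \eqref{splitf} gives
\[
\lambda-o(1)=\ip{Tw_j}{w_j}\le\lambda/2+C_LM\|m_j\|_2^2 .
\]
Thus $\liminf\|m_j\|_2>0$. The functions $m_j^2\le\|w_j(\cdot)\|^2$ are uniformly integrable. So there is $\theta>0$ such that $U_j=\{m_j\ge\theta\}$ has measure at least $\theta$ for large $j$.

\emph{3. Concentration spreads the mass.} By Lemma \ref{major}, $\|\kappa_0(u)\|\le\lambda<M$. Choose $k$ with $M^k\theta\eta>\lambda^k$. For every set $V$ of measure at least $\eta$,
\[
\ip{f^k1_{U_j}}{1_V}\ge M^k\theta\eta-\lambda^k>0 .
\]
So outside a set of measure $\eta$, every point is joined to $U_j$ by an edge of $f^k$. Choose $L'$ such that, outside another set of measure $\eta$, all edges of $f^k$ at a point have $d'\le L'$.

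Let $x$ lie outside both sets. The non-zero values of $f^k$ are at least $1$, so the lower bound in Lemma \ref{split} gives $\ip{\ee'}{(T^kw_j)(x)}\ge C^{-1}e^{-L'}\theta$. But $\|T^kw_j-\lambda^kw_j\|\to0$. Hence there is $\theta'>0$ such that $V_j=\{m_j\ge\theta'\}$ has measure at least $1-3\eta$ for large $j$.

\emph{4. Conclusion.} Along a subsequence, $1_{V_j}$ converges weakly to a function $\chi$ with $0\le\chi\le1$ and $\int\chi\ge1-3\eta$. The set $A=\{\chi\ge2/3\}$ has measure at least $1-9\eta$. By Lemma \ref{split}, the integrand in \eqref{upper} is at least
\[
C^{-1}\theta'^2\,e^{-d'(x,g^{-1}x)}\big(1_{V_j}(x)+1_{V_j}(g^{-1}x)-1\big).
\]
For $B\subset A\cap gA$, passing to the limit gives
\[
\frac{\theta'^2}{3C}\int_Be^{-d'(x,g^{-1}x)}\,d\mu(x)\le C_1\,\mu(B)\,e^{-|g|}.
\]
The constants do not depend on $g$ or $B$. So $d'(x,g^{-1}x)\ge|g|-C$ for every $g$ and almost every $x\in A\cap gA$. It remains to remove a null set from $A$.
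\end{proof}

\section{Rigidity}\label{rig}

The cross-ratio of four distinct points of $\partial Z$ is
\[
(\zeta_1|\zeta_2)+(\zeta_3|\zeta_4)-(\zeta_1|\zeta_4)-(\zeta_3|\zeta_2).
\]
A homeomorphism that preserves it is called M\"obius. We use the following known results.

\begin{itemize}
\item[--] The Patterson--Sullivan measure $\nu$ on $\partial Z$ satisfies $\nu\{\zeta':(\zeta|\zeta')\ge t\}\asymp e^{-ht}$, uniformly in $\zeta$ and $t\ge0$. The measure $\mathfrak m=e^{2h(\zeta|\zeta')}\nu\otimes\nu$ on the space $\partial^2Z$ of pairs of distinct points is $\G$-invariant and ergodic \cite{Bou}, \cite[Ch.~1]{Ro}.
\item[--] The product of a mixing probability-preserving action of a countable group with an ergodic nonsingular action on a non-atomic space is ergodic \cite{SW}.
\item[--] A M\"obius homeomorphism $\partial Z\to\partial Z'$ extends to an isometry $Z\to Z'$ when both spaces are proper geodesically complete trees \cite{Bi1}. The same holds when both are complete simply connected Riemannian surfaces of pinched negative curvature \cite[Thm.~1.1]{Bi2}, which generalizes Otal's theorem \cite{Ot}.
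\end{itemize}

\begin{proof}[Proof of Theorem \ref{C}]
Corollary \ref{expo} gives $h'=h>2$. The isomorphism identifies non-null subsets of $X$ and $X'$, and this identification extends to charts in both directions. Apply Proposition \ref{compare} to each of them with $\eta$ small. We obtain a non-null set $A\subset X$, on which $q$ is injective, such that $|d-d'|\le C$ on $R\cap(A\times A)$.

For $x\in A$, let $y$ run over the points of $A$ equivalent to $x$. The rule $c(x,y)\mapsto c'(x,y)$ is a bijection from a set $\Sigma_x\subset\G$ onto a set $\Sigma'_x\subset\G'$. It sends $1$ to $1$ and changes distances by at most $C$. So it changes Gromov products by at most $3C/2$.

Let $g\ne1$. By Poincar\'e recurrence, for almost every $x\in A$ the set $\Sigma_x$ contains infinitely many positive powers of $g$, and so accumulates at the attracting point of $g$. Such points are dense, so $\Sigma_x$ accumulates on all of $\partial Z$. The same argument in $X'$ shows that $\Sigma'_x$ accumulates on all of $\partial Z'$. The bijection therefore extends to a homeomorphism $F_x:\partial Z\to\partial Z'$, measurable in $x$, with
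\begin{equation}\label{lip}
\big|(F_x\zeta|F_x\zeta')-(\zeta|\zeta')\big|\le3C/2 .
\end{equation}
The cocycle identity gives $F_x\circ c(x,y)=c'(x,y)\circ F_y$ on $R\cap(A\times A)$. This formula extends the family equivariantly to all $x\in X$.

To see that $F_x$ is M\"obius we follow Sullivan's argument \cite{Su}. For $x\in A$, \eqref{lip} and the regularity of $\nu$ and $\nu'$ show that the pull-back of $\nu'$ by $F_x$ is $\psi_x\nu$ for a positive function $\psi_x$. By equivariance this holds for almost all $x\in X$. The pull-back of $\mathfrak m'$ has density
\[
\Theta(x,\zeta,\zeta')=\psi_x(\zeta)\,\psi_x(\zeta')\,e^{2h[(F_x\zeta|F_x\zeta')-(\zeta|\zeta')]}
\]
with respect to $\mathfrak m$. Since $\mathfrak m$ and $\mathfrak m'$ are invariant, $\Theta$ is a $\G$-invariant function on $X\times\partial^2Z$. So it is constant. Thus $(F_x\zeta|F_x\zeta')-(\zeta|\zeta')$ is almost everywhere the sum of a function of $\zeta$ and a function of $\zeta'$. It follows that $F_x$ preserves the cross-ratio of almost every quadruple, and then of every quadruple by continuity.
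\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
Each $F_x$ extends to an isometry $Z\to Z'$, which proves (i). An isometry of these spaces is determined by its boundary map, so the extensions are again measurable and equivariant. Identify $Z'$ with $Z$, so that $\G$ and $\G'$ are cocompact lattices in the isometry group $G$ of $Z$. The map
\[
\Psi:X\to G/\G',\qquad\Psi(x)=F_x^{-1}\G',
\]
is $\G$-equivariant. We claim that it is constant under the hypotheses of (ii).

If $G$ is discrete, then $G/\G'$ is finite, and the claim follows from mixing. This covers surfaces of non-constant curvature. Indeed, their Killing fields are tangent to the level curves of the curvature, so they span at most a line. A one-parameter group normalized by $\G$ would give a $\G$-invariant set of one or two points in $Z\cup\partial Z$, which is impossible.

In constant curvature we combine the Gaussian deformation with an argument of Ioana and Shalom \cite{IS}. The isometry $(e^{-t},\sqrt{1-e^{-2t}}):H\to H\oplus H$ defines an equivariant measure-preserving map $X\times X\to X$, written $(x,\tilde x)\mapsto x_t$. As $t\to0$, $\Psi(x_t)$ tends to $\Psi(x)$ in probability. The action on $X\times X$ is ergodic, so the event $\Psi(x_t)=\Psi(x)$ has probability $0$ or $1$. If it has probability $1$ for some $t>0$, then every bounded function of $\Psi$ is fixed by $\FF(e^{-t})$, and $\Psi$ is constant.

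Suppose that it has probability $0$ for all $t>0$. Since $G/\G'$ is compact, with probability tending to $1$ we can write $\Psi(x_t)=\exp(Y_t)\Psi(x)$ for a unique small $Y_t\ne0$ in $\mathfrak{sl}_2(\mathbf R)$. For each $g\in\G$ we have $Y_t\circ g=\mathrm{Ad}(g)Y_t$ with probability tending to $1$. Any limit of the laws of the lines $\mathbf RY_t$ is then an $\mathrm{Ad}(\G)$-invariant probability measure on the projective space of $\mathfrak{sl}_2(\mathbf R)$. This contradicts Furstenberg's lemma \cite[\S3.2]{Z2}, because $\mathrm{Ad}(\G)$ is unbounded and strongly irreducible. The claim is proved.

So $F_x=\gamma(x)^{-1}F$ for a fixed $F\in G$ and a measurable $\gamma:X\to\G'$. Since $\G$ fixes the point $F^{-1}\G'$, we have $F\G F^{-1}\subset\G'$. Thus $Z/\G$ covers $Z/\G'$ by a local isometry. By symmetry the reverse holds too, so the volumes agree and $F\G F^{-1}=\G'$.

Equivariance now reads $c'(gx,x)=\gamma(gx)^{-1}FgF^{-1}\gamma(x)$. Hence $\Delta(x)=\gamma(x)q(x)$ satisfies $\Delta(gx)=FgF^{-1}\Delta(x)$. This map separates orbits, as $q$ does, and it is injective on each orbit by freeness. It multiplies the measure by a constant, because it does so on each piece of a countable partition. Its image is invariant and non-null, hence conull, and the constant is $1$.
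\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Part (i) is Proposition \ref{bern}. In (ii), isometric surfaces give conjugate actions, and isomorphic singular spaces give isometric surfaces by Theorem \ref{D}. For a free ergodic probability-preserving action of a non-elementary hyperbolic group, $L^\infty(X)$ is the only Cartan subalgebra of the crossed product up to unitary conjugacy \cite{PV}. So by \cite{FM} the factors are stably isomorphic if and only if the singular spaces are isomorphic.
\end{proof}

\emph{Remark.} Two questions are left open. At $h=2$ the exponent equals $2$, and we do not determine $Q(S)$. For a tree with non-discrete isometry group, we show that an isomorphism of singular spaces is an isometry along the leaves, but we do not decide whether the two lattices must be conjugate.

\begin{thebibliography}{99}

\bibitem{AO} Akemann C., Ostrand P., ``On a tensor product $C^*$-algebra associated with the free group on two generators'', J. Math. Soc. Japan 27, \emph{1975}.

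\bibitem{AIM} Arano Y., Isono Y., Marrakchi A., ``Ergodic theory of affine isometric actions on Hilbert spaces'', Geom. Funct. Anal. 31, \emph{2021}.

\bibitem{Ar} Arveson W., ``Notes on extensions of $C^*$-algebras'', Duke Math. J. 44, \emph{1977}.

\bibitem{BFS} Bader U., Furman A., Sauer R., ``Integrable measure equivalence and rigidity of hyperbolic lattices'', Invent. Math. 194, \emph{2013}.

\bibitem{Bi1} Biswas K., ``On Moebius and conformal maps between boundaries of CAT($-1$) spaces'', Ann. Inst. Fourier 65, \emph{2015}.

\bibitem{Bi2} Biswas K., ``Moebius rigidity for simply connected, negatively curved surfaces'', arXiv:1812.11724.

\bibitem{Bou} Bourdon M., ``Structure conforme au bord et flot g\'eod\'esique d'un CAT($-1$)-espace'', Enseign. Math. 41, \emph{1995}.

\bibitem{Bt1} Boutonnet R., ``On solid ergodicity for Gaussian actions'', J. Funct. Anal. 263, \emph{2012}.

\bibitem{Bt2} Boutonnet R., ``$W^*$-superrigidity of mixing Gaussian actions of rigid groups'', Adv. Math. 244, \emph{2013}.

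\bibitem{Bow} Bowen L., ``Stable orbit equivalence of Bernoulli shifts over free groups'', Groups Geom. Dyn. 5, \emph{2011}.

\bibitem{CI} Chifan I., Ioana A., ``Ergodic subequivalence relations induced by a Bernoulli action'', Geom. Funct. Anal. 20, \emph{2010}.

\bibitem{Co} Connes A., ``Sur la th\'eorie non commutative de l'int\'egration'', Lecture Notes in Math. 725, \emph{1979}.

\bibitem{Coo} Coornaert M., ``Mesures de Patterson--Sullivan sur le bord d'un espace hyperbolique au sens de Gromov'', Pacific J. Math. 159, \emph{1993}.

\bibitem{CHH} Cowling M., Haagerup U., Howe R., ``Almost $L^2$ matrix coefficients'', J. Reine Angew. Math. 387, \emph{1988}.

\bibitem{FM} Feldman J., Moore C., ``Ergodic equivalence relations, cohomology, and von Neumann algebras I, II'', Trans. Amer. Math. Soc. 234, \emph{1977}.

\bibitem{Ga} Gaboriau D., ``Co\^ut des relations d'\'equivalence et des groupes'', Invent. Math. 139, \emph{2000}; ``Invariants $\ell^2$ de relations d'\'equivalence et de groupes'', Publ. Math. IH\'ES 95, \emph{2002}.

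\bibitem{GP} Gaboriau D., Popa S., ``An uncountable family of nonorbit equivalent actions of $\mathbb F_n$'', J. Amer. Math. Soc. 18, \emph{2005}.

\bibitem{Gr} Gromov M., ``Spaces and questions'', Geom. Funct. Anal., Special Volume, Part I, \emph{2000}.

\bibitem{Io} Ioana A., ``Orbit equivalence and Borel reducibility rigidity for profinite actions with spectral gap'', J. Eur. Math. Soc. 18, \emph{2016}.

\bibitem{IS} Ioana A., Shalom Y., ``Rigidity for equivalence relations on homogeneous spaces'', Groups Geom. Dyn. 7, \emph{2013}.

\bibitem{Ja} Janson S., ``Gaussian Hilbert spaces'', Cambridge University Press, \emph{1997}.

\bibitem{NS} Nica B., \v Spakula J., ``Strong hyperbolicity'', Groups Geom. Dyn. 10, \emph{2016}.

\bibitem{Ot} Otal J.-P., ``Le spectre marqu\'e des longueurs des surfaces \`a courbure n\'egative'', Ann. of Math. 131, \emph{1990}.

\bibitem{Pi} Pichot M., ``Sur les espaces mesur\'es singuliers I. \'Etude m\'etrique-mesur\'ee'', arXiv preprint, \emph{2004}.

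\bibitem{Po} Popa S., ``Cocycle and orbit equivalence superrigidity for malleable actions of $w$-rigid groups'', Invent. Math. 170, \emph{2007}.

\bibitem{PV} Popa S., Vaes S., ``Unique Cartan decomposition for $\mathrm{II}_1$ factors arising from arbitrary actions of hyperbolic groups'', J. Reine Angew. Math. 694, \emph{2014}.

\bibitem{Ro} Roblin T., ``Ergodicit\'e et \'equidistribution en courbure n\'egative'', M\'em. Soc. Math. Fr. 95, \emph{2003}.

\bibitem{SW} Schmidt K., Walters P., ``Mildly mixing actions of locally compact groups'', Proc. London Math. Soc. 45, \emph{1982}.

\bibitem{Su} Sullivan D., ``Discrete conformal groups and measurable dynamics'', Bull. Amer. Math. Soc. 6, \emph{1982}.

\bibitem{Z1} Zimmer R., ``Strong rigidity for ergodic actions of semisimple Lie groups'', Ann. of Math. 112, \emph{1980}.

\bibitem{Z2} Zimmer R., ``Ergodic theory and semisimple groups'', Birkh\"auser, \emph{1984}.

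\end{thebibliography}
\end{document}
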